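\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}\newcommand{\D}{\mathcal D}
\newcommand{\Tc}{\mathcal T}\newcommand{\Nc}{\mathcal N}
\newcommand{\Rc}{\mathcal R}\newcommand{\Zc}{\mathcal Z}
\newcommand{\Vc}{\mathcal V}\newcommand{\Ss}{\mathsf S}
\newcommand{\ks}{\mathsf k}\newcommand{\ls}{\mathsf l}
\newcommand{\eps}{\varepsilon}\newcommand{\om}{\omega}
\newcommand{\tom}{\widetilde\omega}\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\dist}{dist}

\title[Infinite growth of Sobolev norms on irrational tori]
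{One-way beatings and infinite growth of Sobolev norms for the cubic
Schr\"odinger equation on irrational tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the defocusing cubic Schr\"odinger equation
\[
i\partial_tu+\partial_x^2u+\alpha\,\partial_y^2u=|u|^2u,\qquad (t,x,y)\in\R\times\T^2 .
\]
For every irrational $\alpha>0$ and every $s>1$, we construct solutions with
arbitrarily small data in $H^s$ such that $\|u(t)\|_{H^s}\to\infty$ as
$t\to+\infty$. This answers Bourgain's question on unbounded orbits for all
irrational rectangular tori. The resonances which these tori lack are supplied
by a one-dimensional solution, which acts as a time-dependent potential.

\medskip\noindent\textsc{R\'esum\'e.}
Pour tout $\alpha>0$ irrationnel et tout $s>1$, nous construisons des solutions
de cette \'equation, de donn\'ee arbitrairement petite dans $H^s$, dont la norme
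$H^s$ tend vers l'infini. Les r\'esonances n\'ecessaires sont fournies par une
solution unidimensionnelle, qui joue le r\^ole d'un potentiel d\'ependant du temps.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{General introduction}
Let $\T=\R/2\pi\Z$ and $\alpha>0$. After a rescaling, the defocusing cubic
Schr\"odinger equation on a rectangular two-torus reads
\begin{equation}\label{nls}
i\partial_tu+\partial_x^2u+\alpha\,\partial_y^2u=|u|^2u,\qquad (t,x,y)\in\R\times\T^2 .
\end{equation}
The torus is called irrational when $\alpha\notin\Q$. We write $u_k$ for the
Fourier coefficients and set
\[
\lambda_k=k_1^2+\alpha k_2^2,\qquad \|u\|_{H^s}^2=\sum_{k\in\Z^2}(1+\lambda_k)^s|u_k|^2 .
\]
For $s>1$ the flow is global and smooth on $H^s$, with bounds which are uniform
for bounded data and bounded times (by the argument of \cite{BG}). The $H^1$ norm
stays bounded. Bourgain \cite{Bo} asked whether the $H^s$ norm of a solution on a
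torus can be unbounded; see also \cite[Question 1]{GG}.

On the square torus, Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}
obtained an arbitrarily large but finite growth, and Guardia and Kaloshin
\cite{GuKa} estimated the time it takes. Unbounded orbits were found for modified
nonlinearities \cite{Ha} and on $\R\times\T^2$ \cite{HPTV}. Very recently, Chen
\cite{Ch} constructed infinite cascades for \eqref{nls} on the square torus.

Irrational tori present a further obstacle. Their only exact resonances are
rectangles parallel to the axes, which carry no energy to high frequencies
\cite{SW}. Using quasi-resonances, Giuliani and Guardia \cite{GG} obtained growth by
any finite factor for almost every torus, and finite growth from small data for a
thinner set of tori. To our knowledge, no unbounded orbit was known on any
irrational torus. We construct such orbits on all of them.

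Our starting point is the paper of Gr\'ebert, Paturel and Thomann \cite{GPT}. They
extract a finite-dimensional beating from a resonant normal form, and then use a
nonlinear solution as the time-dependent potential of another equation. Here the
potential is a solution of \eqref{nls} which does not depend on $y$. Its time
frequencies can be tuned so that a chosen family of quasi-resonances becomes exact.

\subsection{A one-way transfer of energy}
The solutions which do not depend on $y$ obey the integrable cubic equation on the
circle. A \emph{finite-gap torus} is one of its invariant tori with finitely many
nonzero actions (see Section \ref{birk}). We always require the indices of these
actions to lie in $5\Z$. For a positive integer $P$ prime to $5$, put
\[
\Lambda_P=\{k\in\Z^2:\ k_1\equiv2k_2 \bmod 5,\ \ P\mid k_2\}.
\]
The space $H^s_P$ of functions in $H^s$ with spectrum in $\Lambda_P$ is invariant
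under \eqref{nls}, and it contains our finite-gap tori.

\begin{theo}\label{thm1}
Let $\alpha>0$ be irrational and $s>1$. Let $q$ be a solution on a finite-gap torus
$\Tc$, let $P_0\ge1$ be prime to $5$, and let $K\ge1$, $0<\delta<1$. There exist a
multiple $P$ of $P_0$ prime to $5$, a solution $q'$ on a finite-gap torus $\Tc'$, and
a solution $u$ of \eqref{nls} in $H^s_P$ such that:
\begin{itemize}
\item $\|u(0)-q(0)\|_{H^s}\le\delta$;
\item $\|u(t)-q'(t)\|_{H^s}\to0$ exponentially as $t\to+\infty$, and every point of
$\Tc'$ has $H^s$ norm larger than $K$;
\item the points $u(t)$, $t\ge0$, and the points of $\Tc'$ are at distance at most
$\delta$ from $\Tc$ in $L^2$, and at most $4K$ in $H^s$.
\end{itemize}
\end{theo}

In contrast with a periodic beating, the energy never comes back. The solution
settles on a new integrable torus, so the process can be started again. This is
compatible with the conservation laws: the transfer takes place at a very high
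frequency $N$ and involves an energy $O(N^{2-2s})$.

\subsection{Infinite growth of Sobolev norms}
Chaining infinitely many transfers gives the main result.

\begin{theo}\label{thm2}
Let $\alpha>0$ be irrational, $s>1$ and $\eps>0$. There is a solution
$u\in\mathcal C(\R;H^s(\T^2))$ of \eqref{nls} such that
\[
\|u(0)\|_{H^s}\le\eps\qquad\text{and}\qquad\lim_{t\to+\infty}\|u(t)\|_{H^s}=+\infty .
\]
\end{theo}

There is no Diophantine or Liouville condition on $\alpha$, and the conclusion is
a true limit.

\begin{rema}
By taking functions of two variables, the theorem extends to every rectangular torus
of dimension $d\ge2$ for which some ratio of squared side lengths is irrational. The
proof gives no rate of growth. The datum depends on $s$ and is not claimed to be
smooth. Rational $\alpha$ is not covered.
\end{rema}

Several ingredients come from elsewhere. The dilation of a resonant set by rational
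approximations of $\sqrt\alpha$ is from \cite{GG}. Normal forms around finite-gap
tori in $\T^2$ were developed in \cite{MP,GHHMP}, and \cite{GHHMP} obtains finite
growth near them for $0<s<1$. The generic choice of frequencies follows
\cite{CKSTT}. The final step is a transition chain in the sense of Arnold \cite{Ar},
treated with the usual tools of exponential dichotomies \cite{He}. Nothing from
\cite{Ch} is used. We have seen only part of its introduction, so we make no
comparison of methods.

\subsection{Plan of the paper}
In Section \ref{S2} we tune a finite-gap torus and reduce the nearby dynamics to a
system of three-wave interactions. Section \ref{S3} is devoted to this system.
Theorem \ref{thm1} is proved in Section \ref{S4}, and Theorem \ref{thm2} in Section
\ref{S5}. Throughout, $\alpha\notin\Q$ and $s>1$ are fixed.

\section{The normal form}\label{S2}

\subsection{Principle of the result}
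Write $u=Q+w$, where $Q$ is a finite-gap solution. The equation for $w$ contains the
quadratic terms $\bar Qw^2+2Q|w|^2$. We arrange four things.
\begin{itemize}
\item The \emph{internal modes} of $w$ are grouped in triads $(k,l;k+l)$ of size $N$,
for which $\lambda_k+\lambda_l-\lambda_{k+l}$ stays bounded as $N\to\infty$.
\item For each triad, one time harmonic of $Q$ cancels this mismatch, together with
the frequency corrections caused by $Q$.
\item The \emph{external modes} are not excited. The congruence modulo $5$ removes
the rectangles parallel to the axes, which would excite them.
\item The reduced system has an orbit which ends on the axis $k_2=0$, at a frequency
much higher than those where it starts.
\end{itemize}

\subsection{Birkhoff coordinates on the circle}\label{birk}
Let $h^m$ be the space of complex sequences with $\sum\langle n\rangle^{2m}|z_n|^2<\infty$.
Put $I_n=|z_n|^2$ and $M=\sum I_n$. Up to normalisation, the following facts are
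proved in \cite{GKa,KST1,KST2}; see also \cite[Section 3]{BKM} and
\cite[Section 2]{GHHMP}.

\begin{theo}\label{cited}
There is a map $\Psi$, which is a real analytic diffeomorphism $h^m\to H^m(\T)$ for
every integer $m\ge0$, with the following properties.
\begin{itemize}
\item[(B1)] $\Psi(0)=0$, $d\Psi(0)z=\sum z_ne^{inx}$, and $\Psi-d\Psi(0)$ is real
analytic from $h^1$ to $H^2$.
\item[(B2)] $\|\Psi(z)\|^2_{L^2}=M$, and $z_n\mapsto e^{i(a+nb)}z_n$ corresponds to
$u\mapsto e^{ia}u(\cdot+b)$.
\item[(B3)] On $h^1$, the equation $i\partial_tu+\partial_x^2u=|u|^2u$ becomes
$i\dot z_n=\om_n(I)z_n$, where $\om$ is the gradient of a function of $I$. The map
$I\mapsto(\om_n-n^2)_n\in\ell^\infty$ is real analytic for the norm
$\sum\langle n\rangle^2|I_n|$, up to the boundary of the cone $I\geq0$.
\item[(B4)] Put $\tom_n=\om_n-2M$, and let $I$ be supported in a fixed finite set.
Then $\tom_n=n^2-I_n+O(|I|^2)$ as $I\to0$, and $\tom_n-n^2\to0$ as $|n|\to\infty$,
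locally uniformly in $I$.
\end{itemize}
\end{theo}

By Vitali's theorem, the last convergence also holds in $\mathcal C^1$. Since
$\partial_{I_j}\om_n=\partial_{I_n}\om_j$, (B3) gives, locally and for each fixed $n$,
\begin{equation}\label{lip}
|\om_n(I)-\om_n(I')|\le C\sum_j|I_j-I'_j| .
\end{equation}
For $I$ finitely supported, the torus $\Tc(I)$ is parametrised by
\[
Q(\theta)=\Psi\big((\sqrt{I_n}e^{-i\theta_n})_n\big)=\sum_\ell Q_\ell\,e^{-i\ell\cdot\theta}e^{i\pi(\ell)x},
\qquad \pi(\ell)=\sum_n n\ell_n .
\]
This form follows from (B2), and only vectors with $\sum\ell_n=1$ occur. We write
$|\ell|=\sum|\ell_n|$, and $(e_n)$ is the canonical basis.

Fix a finite set $\A$, a compact set $\mathcal K\subset(0,\infty)^\A$ of actions, and
a finite set $\A'$ disjoint from $\A$. Expand $\Psi$ in a Fourier series in
$(\theta_n)_{n\in\A}$ and a Taylor series in $(z_p,\bar z_p)_{p\in\A'}$. Each monomial
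has a harmonic $\ell$ and a Taylor degree, and it multiplies the single exponential
$e^{i\pi(\ell)x}$. Cauchy's estimates in $h^0$ give
\begin{equation}\label{cauchy}
|\text{coefficient}|\le C^{1+\mathrm{degree}}\,e^{-2a|\ell|},
\end{equation}
where $C$ and $a>0$ depend on $\A'$ only through its cardinality.

\begin{lemm}\label{remote}
Let $\A'$ vary, with fixed cardinality, so that $\min_{p\in\A'}|p|\to\infty$. The
following limits hold at $I_{\A'}=0$, uniformly on $\mathcal K$.
\begin{itemize}
\item[(i)] $\partial\tom_p/\partial I_{p'}\to-\delta_{pp'}$ for $p,p'\in\A'$.
\item[(ii)] If $0\neq n\in\A$ and $p,p+n\in\A'$, the coefficient $\Gamma$ of
$e^{-i\theta_n}z_p\bar z_{p+n}$ satisfies
$(\om_n+\om_p-\om_{p+n})\Gamma-2Q_{e_n}\to0$.
\end{itemize}
\end{lemm}

\begin{proof}
We argue along sequences and label the elements of $\A'$. After extraction, each
coefficient converges, and each divisor $\ell\cdot\om-\pi(\ell)^2$ is bounded or tends
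to infinity. By \eqref{cauchy}, we may pass to the limit term by term in products.

By (B1), the derivative of $\Psi-d\Psi(0)$ with respect to $z_p$ or $\bar z_p$ is
$O(|p|)$ in $H^2$. Its terms have frequency $\pm p+O(|\ell|)$. Hence the only terms of
degree one which survive in the limit are the $z_pe^{ipx}$, with coefficient $1$.

The Fourier coefficients of a solution satisfy
\[
i\dot u_p-(p^2+2M)u_p=-|u_p|^2u_p+\sum_{\substack{j_1-j_2+j_3=p\\ j_1,j_3\ne p}}u_{j_1}\bar u_{j_2}u_{j_3}.
\]
Take the coefficient of $z_p|z_{p'}|^2$. On the left we get
$(1+o(1))\,\partial\tom_p/\partial I_{p'}+o(1)$, and the right side is bounded. So all
first derivatives of the frequencies are bounded. The equation then shows that, in
degree at most $3$, each coefficient times its divisor is bounded. In these degrees,
only terms with bounded divisor survive.

Consider a surviving product in the last sum. The alternating sum of its three
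divisors is $\om_p-p^2+2(j_1-p)(j_3-p)$, so $j_1,j_2,j_3=p+O(1)$. Each factor thus has
degree at least one, hence exactly one. But $z_{j_1}\bar z_{j_2}z_{j_3}=z_p|z_{p'}|^2$
forces $j_1=p$ or $j_3=p$. So the sum contributes nothing. In the same way,
$-|u_p|^2u_p$ contributes $-\delta_{pp'}$. This proves (i).

For (ii), $(\om_n+\om_p-\om_{p+n})\Gamma$ is the coefficient of
$e^{-i\theta_n}z_p\bar z_{p+n}$ in $|u|^2u$. Terms of $u$ which contain
$z_p\bar z_{p+n}$ or its conjugate have divisor $\mp2np+O(1)$ and disappear. The
products with two factors of degree one give $2Q_{e_n}$.
\end{proof}

\subsection{Choice of the frequencies}

\begin{lemm}\label{arith}
There is a sequence of pairs of integers $N,P\to+\infty$ with $P_0\mid P$ and
$N\equiv P\not\equiv0\bmod5$, such that $\beta_N:=\alpha P^2-N^2$ converges to an
irrational number $\beta$.
\end{lemm}

\begin{proof}
Let $F=\alpha y^2-x^2$ and $F_t=t(\sqrt\alpha y-x)^2+t^{-1}(\sqrt\alpha y+x)^2\ge2|F|$.
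The determinant of $F_t$ is constant, so its minimum on $\Z^2\setminus\{0\}$ is bounded.
On each fixed nonzero integer vector, $F_t\to\infty$ as $t\to\infty$. Hence there are
$t_j\to\infty$ at which two independent vectors realise the minimum. They form a basis
of $\Z^2$, in which $F_{t_j}$ and $F$ have bounded coefficients.

After extraction, these bases are constant modulo $5P_0$, and the expressions of $F$
converge to a form $F_\infty$ of discriminant $4\alpha\notin\Q$. The conditions
$x\equiv y\equiv1\bmod 5$ and $P_0\mid y$ hold on a fixed coset of $5P_0\Z^2$ in the new
coordinates. If $F_\infty$ were rational on this coset, second differences would show
that its coefficients are rational. So it is irrational at some point of the coset.
The integer vectors with these coordinates tend to infinity and satisfy
$\sqrt\alpha y-x\to0$. We take them, up to a common sign, as $(N,P)$.
\end{proof}

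\begin{defi}\label{net}
A \emph{network of length $m$} is a set $\Ss\subset\Lambda_1$ of distinct vectors
\[
c^0,\dots,c^{m+1},\qquad h^0,\dots,h^m,\qquad a^1,\dots,a^m,\qquad l^1,\dots,l^m
\]
which satisfy the $2m+1$ relations, called \emph{triads},
\[
c^j=c^{j+1}+h^j\quad(0\le j\le m),\qquad a^j=h^j+l^j\quad(1\le j\le m),
\]
and conditions (N1)--(N3) below. We index the triads by $i$. The left side of a triad
is its \emph{top}, and $d_i$ is the product of the second coordinates of its two
summands. We put $\Ss_0=\{c^0,a^1,\dots,a^m\}$.
\begin{itemize}
\item[(N1)] All first coordinates are nonzero. The second coordinate vanishes on
$\Ss_0$ and is prime to $5$ on $\Ss\setminus\Ss_0$.
\item[(N2)] The summands of a triad are orthogonal for the Euclidean product.
Conversely, if $\ks,\ls$ are nonzero and orthogonal, and two of $\ks,\ls,\ks+\ls$ lie in
$\Ss$, then these vectors form a triad.
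\item[(N3)] If $(A,0)\in\Ss_0$ is not the top of triad $i$, then $-d_i$ and $A^2+4d_i$
are not both squares in $\Q$.
\end{itemize}
The network is \emph{$H$-free} if $\sum j_id_i\ne0$ for all integer vectors $j$ with
$0<|j|\le H$.
\end{defi}

These properties are preserved under dilation by an integer $\nu\equiv1\bmod5$.
Networks are constructed in Lemma \ref{geom}.\begin{lemm}\label{tune1}
Let $I^0$ be finitely supported in $5\Z$, and let $m$ and $\delta>0$ be given. There is
$H$ such that every $H$-free network of length $m$ has a dilate with the following
property. There are disjoint finite sets $\A,\A'\subset5\Z$ and an action $I^\infty$
with support $\A\supset\operatorname{supp}I^0$ such that:
\begin{itemize}
\item[(a)] $\A$ contains distinct nonzero integers $n_i$, one for each triad, and $\A'$
consists of the distinct integers $p_i$, $p_i+n_i$;
\item[(b)] the vectors $\ell^i=e_{n_i}+e_{p_i}-e_{p_i+n_i}$ satisfy
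$\ell^i\cdot\tom(I^\infty)=-2\beta d_i$;
\item[(c)] at $I^\infty$, the map $I_{\A\cup\A'}\mapsto\tom_{\A\cup\A'}$ is a local
diffeomorphism, the map $I_\A\mapsto(\ell^i\cdot\tom)_i$ is a submersion, and the
coefficients $\Gamma_i$ of $e^{-i\theta_{n_i}}z_{p_i}\bar z_{p_i+n_i}$ are nonzero;
\item[(d)] the parametrisations of $\Tc(I^\infty)$ and $\Tc(I^0)$ differ by at most
$\delta/4$ in $H^s$.
\end{itemize}
\end{lemm}

\begin{proof}
Choose the $n_i$ freely and let $\A=\operatorname{supp}I^0\cup\{n_i\}$. The functions
$Q_{e_{n_i}}$ and $\det(\partial\tom_\A/\partial I_\A)$ are analytic on $(0,\infty)^\A$.
By (B1) and (B4), they are not identically zero. Choose a small closed ball
$\mathcal K$ on which they do not vanish, (d) holds, and $\tom_\A$ is injective. Its
image contains a cube with centre $\om^*$ and half-side $2\epsilon>0$.

If $H$ is large, the vector $(d_i/n_i)_i$ has no small integer relation. Testing against
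a Fej\'er kernel shows that the line it spans is then as dense as we like modulo
$\Z^{2m+1}$. This line has an integer period. By Weyl's theorem, the numbers
$\beta\nu^2/5$ with $\nu\equiv1\bmod5$ are equidistributed modulo that period. So there
are arbitrarily large such $\nu$, and $p_i\in5\Z$, with
\[
|\om^*_{n_i}-n_i^2-2n_ip_i+2\beta\nu^2d_i|\le\epsilon\qquad\text{for all }i .
\]
Here $p_i\sim\beta\nu^2d_i/n_i$, so (a) holds for large $\nu$. By (B4),
\[
\ell^i\cdot\tom=\tom_{n_i}-n_i^2-2n_ip_i+o(1)\quad\text{in }\mathcal C^1(\mathcal K).
\]
Brouwer's theorem gives $I^\infty\in\mathcal K$ satisfying (b) for the network $\nu\Ss$.
The off-diagonal blocks of the symmetric matrix $\partial\tom/\partial I$ tend to zero
by (B4). So (c) follows from Lemma \ref{remote}.
\end{proof}

We now fix the parameters. Let $\bar s=\lceil s\rceil$ and
$\gamma=(1+s-\bar s)/(100s)$. Fix constants $\eta_0>0$ and $g_i>0$, and a dilated
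network as in Lemma \ref{tune1}, with $H\ge s/\gamma+5$. Let $N\to\infty$ along the
sequence of Lemma \ref{arith}, and put
\[
\rho=N^{-\gamma},\quad \eta=\eta_0N^{-s},\quad\kappa=\rho^2\eta,\quad
R=\rho^3N,\quad L=\log^2N,\quad\vt=\rho^{-8}N^{-1}.
\]
The amplitude of the modes in $\A'$ will be of order $\rho$, that of the internal modes
of order $\eta$, and $\kappa$ will be the rate of transfer. Until the end of Section
\ref{S4}, implicit constants do not depend on $N$.

The internal modes form the set
\[
S=\{(N\ks_1,P\ks_2):\ks\in\Ss\}\subset\Lambda_P,
\]
and $S_0$ is the image of $\Ss_0$. The low modes form the set
$\B=\{k\in\Lambda_P:|k_1|\le R,\ k_2=0\}$, and the external modes form the set
$\mathcal O=\Lambda_P\setminus(S\cup\B)$. We write $u^\perp$ for the part of $u$
with $k_2\ne0$.

We use the weight $W(k)=1+\rho^3N^{-1}\big((|k_1|-N)_++|k_2|\big)$ and the norms
$\|u\|=\|W^su_k\|_{\ell^2}$ and $\|u\|_*=\|W^su_k\|_{\ell^1}$. For spectra in $\Lambda_P$,
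\begin{equation}\label{norms}
\|uv\|\lesssim\|u\|_*\|v\|,\qquad \|u\|_*\lesssim\rho^{-3}N^{1/2}\|u\|,\qquad
\|u\|_{H^s}\lesssim\rho^{-3s}N^s\|u\| .
\end{equation}

\subsection{The linear normal form}
Let $I$ be supported in $\A\cup\A'$ and close to $I^\infty$, with $I_{\A'}=O(\rho^2)$.
Write $|\ell|'=\sum_{p\in\A'}|\ell_p|$. By \eqref{cauchy},
\begin{equation}\label{Qbound}
\sum_\ell e^{a|\ell|}\rho^{-|\ell|'/2}|Q_\ell|\lesssim1 .
\end{equation}
The equation linearised at $Q$ is $\dot w=(\D+\Vc_Q)w$, where
\[
\D=i(\partial_x^2+\alpha\partial_y^2),\qquad\Vc_Qw=-i(2|Q|^2w+Q^2\bar w).
\]
Use the coordinates $w_k^+=w_k$ and $w_k^-=\bar w_k$. Consider the real-linear operators
$X=\sum X_\ell e^{-i\ell\cdot\theta}$ such that the entry $((k,\sigma),(k',\sigma'))$ of
$X_\ell$ vanishes unless
\[
\sigma-\sigma'=\textstyle\sum\ell_n\qquad\text{and}\qquad\sigma k-\sigma'k'=(\pi(\ell),0).
\]
They form a Banach algebra for the norm
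$|X|_a=\sum e^{a|\ell|}\rho^{-|\ell|'/2}\sup|X_\ell|$, where the supremum is over the
entries. This norm controls $X$ and $\partial_\theta X$ as operators for all the norms
used below. We have $|\Vc_Q|_a\lesssim1$.

Call an entry \emph{normal} in any of three cases: it is diagonal; or $k,k'\in\B$; or
$\sigma=\sigma'$, $k_2=k'_2$ and $|k_1|,|k_1'|\le R$.

\begin{lemm}\label{lin}
There are operators $\Xi,\Zc,\mathcal P$ in this class, continuous in $I$, with
\[
\Xi^{-1}(\D+\Vc_Q)\Xi-\Xi^{-1}\om\cdot\partial_\theta\Xi=\D+\Zc+\mathcal P
\]
and $|\Xi^{\pm1}-1|_a\lesssim R^{-1}$, $|\Zc|_a\lesssim1$, $|\mathcal P|_{a/2}\le\eta^2$.
The operator $\Zc$ is Hamiltonian and has only normal entries, with $|\ell|\le L$. On a
mode with $|k_1|>R$, it acts as multiplication by $-iZ_k(\theta)$, where $Z_k$ is real
and $|Z_k-2M|_a\lesssim L/R$.
\end{lemm}

\begin{proof}
An entry which is not normal and has $|\ell|\le L$ satisfies
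$|\sigma\lambda_k-\sigma'\lambda_{k'}|\ge R$. Indeed, if $\sigma=\sigma'$, then
$0<|k_1-k'_1|\lesssim L$ and $\max(|k_1|,|k'_1|)>R$. If $\sigma\ne\sigma'$, then one of
$k,k'$ lies outside $\B$.

Suppose we have reached $\D+\Zc+\Vc$, with $\Zc$ normal and $|\Zc|_a,|\Vc|_a\lesssim1$.
Set aside the harmonics $|\ell|>L$ of $\Vc$; they are $O(e^{-aL/2})$ for $|\cdot|_{a/2}$.
Add the remaining normal entries to $\Zc$. Remove the others by conjugating with $e^X$,
where $[\D,X]$ is their opposite. Then $X$ is Hamiltonian and $|X|_a\le|\Vc|_a/R$. The
Lie series gives a new remainder of size $O(L|\Vc|_a/R)$.

A bounded number of such steps, starting from $\Zc=0$, is enough. The first step
contributes $2M$ to $Z_k$, and the others contribute $O(L/R)$.
\end{proof}

The weight $W$ is constant on each block $\{|k_1|\le R,\ k_2\text{ fixed}\}$. So on the
modes outside $\B$, the flow of $\D+\Zc$ preserves both $\|\cdot\|$ and the $L^2$ norm.
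For $k\in S$, let $\Omega_k$ be $\lambda_k$ plus the mean value of $Z_k$.

\begin{lemm}\label{tune2}
For $N$ large, one can choose $I\to I^\infty$ as above such that:
\begin{itemize}
\item[(a)] $g_i^N:=2\rho^{-2}|Q_{\ell^i}|$ tends to $g_i$;
\item[(b)] for the $i$-th triad $(k,l;k+l)$, we have
$\ell^i\cdot\om=\Omega_k+\Omega_l-\Omega_{k+l}$;
\item[(c)] $\dist(\ell\cdot\tom+2\beta_Nd,\Z)\ge\rho^4$ for all integers $|d|\le L$ and
all $\ell\notin\sum\Z\ell^i$ with $|\ell|\le L$.
\end{itemize}
\end{lemm}

\begin{proof}
Since $\lambda_k+\lambda_l-\lambda_{k+l}=-2\beta_Nd_i$, condition (b) reads
\begin{equation}\label{tuned}
\ell^i\cdot\tom=-2\beta_Nd_i+\epsilon_i(I),\qquad\epsilon_i\text{ continuous},\quad\epsilon_i=O(L/R).
\end{equation}
First set $I_{p_i}=I_{p_i+n_i}=\rho^2g_i/(2|\Gamma_i|)$. Use the submersion to solve
$\ell^i\cdot\tom=-2\beta_Nd_i$ with $I_\A\to I^\infty$.

Now take as coordinates the numbers $\ell^i\cdot\tom$ and the vector $\xi$ of all $\tom_n$
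whose index is not of the form $p_i+n_i$. Let $\xi$ vary in a cube of side $\rho^3$. If
$\ell\notin\sum\Z\ell^i$, then $\ell\cdot\tom$ is an affine function of $\xi$ with a nonzero
integer gradient. So (c), with $2\rho^4$ on the right, fails on a fraction $O(\rho)$ of
the cube for each pair $(\ell,d)$. There are $L^{O(1)}$ pairs, so a good $\xi$ exists.

Keep this $\xi$ and solve \eqref{tuned} by Brouwer's theorem. This moves $\tom$ by
$O(L/R)$, so (c) holds. In total the actions have moved by $O(\rho^3)$, so (a) holds.
\end{proof}

\subsection{Description of the resonant normal form}
Each monomial of
\[
\mathcal Q(w)=-i(\bar Qw^2+2Q|w|^2)
\]
comes from an \emph{interaction}. This is a harmonic $\ell$ of $Q$, with three modes of
$\Lambda_P$ such that $k+k'=k''+(\pi,0)$, where $\pi=\pi(\ell)\in5\Z$. Two of the modes
are the factors of the monomial, and the third is its output. The divisor is
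\[
\lambda_k+\lambda_{k'}-\lambda_{k''}-\ell\cdot\tom=\pi^2-2\Theta-\ell\cdot\tom,\qquad
\Theta=(k_1-\pi)(k'_1-\pi)+\alpha k_2k'_2 .
\]
The interaction is \emph{slow} if $|\Theta|<N/2$. It is \emph{trivial} if $k$ or $k'$
equals $(\pi,0)$.

\begin{lemm}\label{slow}
Consider a slow nontrivial interaction with $|\ell|\le L$ and with at least one mode in $S$.
\begin{itemize}
\item[(i)] If $k''\in S$, then $|k_1|,|k_1'|>R$.
\item[(ii)] None of the three modes lies in $\B$.
\item[(iii)] If two of the modes lie in $S$, the three modes form a triad and $\pi=0$.
\item[(iv)] If $k''\in S$, the divisor has modulus at least $\rho^4$, except possibly in
the following cases:
\begin{itemize}
\item[(R1)] the modes form the $i$-th triad and $\ell=\ell^i$;
\item[(R2)] $k''\notin S_0$, $k,k'\in\mathcal O$, and $\ell=\ell^i$ for some $i$;
\item[(R3)] $\ell=\sum j_i\ell^i$ with $|j|\ge3$.
\end{itemize}
\end{itemize}
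\end{lemm}

\begin{proof}
(i) Suppose $|k_1|\le R$. Then $k'_1-\pi=k''_1-k_1$ has modulus between $N/2$ and $CN$.
The first term of $\Theta$ is $o(N^2)$, so $k_2k_2'=0$, and then $k_1=\pi$. As
$k\in\Lambda_P$, this gives $5\mid k_2$. Nontriviality gives $k_2\ne0$, so $k'_2=0$ and
$k_2=k''_2$. This contradicts (N1).

(ii) By (i) we may assume $k\in S$. If $k'\in\B$, then $\Theta=(k_1-\pi)(k'_1-\pi)$, so the
interaction is trivial. If $k''\in\B$, then $\Theta=-\lambda_k+o(N^2)$, so it is not slow.

(iii) If $k,k'\in S$, then $\Theta=N^2\,\ks\cdot\ks'-N\pi(\ks_1+\ks'_1)+O(L^2)$. If
$k,k''\in S$, then
$\Theta=N^2\,\ks\cdot(\ks''-\ks)-N\pi(\ks''_1-\ks_1)+O(1)$, and $\ks''\ne\ks$ by
nontriviality. In both cases the scalar product must vanish. Then (N2) gives a triad,
and (N1) gives $\pi=0$.

(iv) Slowness implies $|k|,|k'|\lesssim N$, so the integer $d=k_2k'_2/P^2$ is bounded. The
divisor lies in $\Z-2\beta_Nd-\ell\cdot\tom$. By Lemma \ref{tune2}(c), we may assume
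$\ell=\sum j_i\ell^i$. Since $\sum j_i=1$, either (R3) holds or $\ell=\ell^i$. In the
latter case $\pi=0$, and by \eqref{tuned} the divisor is
\[
-2(k_1k'_1+N^2d)-2\beta_N(d-d_i)+o(1).
\]
As $\beta\notin\Q$, it stays away from zero unless $d=d_i$ and $k_1k'_1=-N^2d_i$. Assume
these equalities.

If the modes form a triad, it is the $i$-th one, because the $d_i$ are distinct.
Otherwise $k,k'\in\mathcal O$, and we must exclude $k''=(NA,0)\in S_0$. In that case
$-d_i=(k_2/P)^2$ and $A^2+4d_i=(k_1-k'_1)^2/N^2$. By (N3), $k''$ is the top of triad $i$.
So $k,k'$ are its summands with their first coordinates exchanged. These coordinates
are opposite and nonzero modulo $5$, so $k\notin\Lambda_P$, a contradiction.
\end{proof}

The \emph{reduced system} on $\C^S$ is $b'=X_g(b)$. The $i$-th triad $(k,l;k+l)$
contributes
\begin{equation}\label{model}
-g_ib_kb_l\ \text{ to }b'_{k+l},\qquad g_ib_{k+l}\bar b_l\ \text{ to }b'_k,\qquad
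g_ib_{k+l}\bar b_k\ \text{ to }b'_l .
\end{equation}
Given $\theta^0$, we call phases $(\varphi_k)_{k\in S}$ \emph{adapted} if, for each triad,
\[
iQ_{\ell^i}\exp\big(-i(\ell^i\cdot\theta^0+\varphi_{k+l}-\varphi_k-\varphi_l)\big)>0 .
\]
The phases on $S_0$ and on the $h^j$ may be chosen freely; the others are then
determined. We use the reversed slow time $\tau=-\kappa t$.

\begin{prop}\label{NF}
Fix $C_0>0$. Let $u(0)\in H^s_P$ satisfy $\|u(0)-Q(\theta^0)-\zeta^0\|\lesssim\vt\eta$,
where $\zeta^0=O(\eta)$ is supported in $S$, and let $(\varphi_k)$ be adapted. For $N$
large, there are functions $\theta$, $b$, $r$, depending continuously on $u(0)$, and real
phases $\phi_k$ with $\phi_k(0)=\varphi_k$, with the following properties. The function
$r$ has spectrum in $\mathcal O$, and $b_k(0)=\eta^{-1}e^{i\varphi_k}\zeta^0_k+O(\vt)$. Put
\[
\zeta_S=\eta\sum_{k\in S}e^{-i\phi_k}b_ke^{ik\cdot(x,y)},\qquad\zeta=\zeta_S+\eta r .
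\]
In both directions of time, as long as
\begin{equation}\label{aslong}
|\tau|\le L,\qquad|b|\le C_0,\qquad\Big|\int_0^\tau|b^\perp|\,d\tau'\Big|\le C_0,
\end{equation}
these functions are defined and satisfy
\begin{gather}
\|u-Q(\theta)-\zeta_S\|_{H^s}=o(1),\qquad\theta=\theta^0+\om t+O(\rho),\label{e1}\\
b'=X_{g^N}(b)+\Rc,\qquad|\Rc|\lesssim\rho,\qquad
|\Rc^\perp|\lesssim\rho\big(|b^\perp|+\|r^\perp\|\big),\label{e2}\\
\Big|\frac d{d\tau}\|r^\perp\|\Big|\lesssim\rho|b^\perp|+(\rho+|b^\perp|)\|r^\perp\|,\qquad
\|u^\perp-\zeta^\perp\|\lesssim\rho\|\zeta^\perp\| .\label{e3}
\end{gather}
Estimates \eqref{e2} and \eqref{e3} also hold with the $L^2$ norm in place of $\|\cdot\|$.
\end{prop}

\begin{proof}
$\bullet$ \emph{Quadratic terms.} Let $\mu=\|\zeta_S\|_{L^2}^2$. We sort the monomials of
$\mathcal Q(\zeta)$ into five classes, taken in this order:
\begin{itemize}
\item[(a)] those of $-4i\eta\,\Pi_{\mathcal O}\big(\operatorname{Re}(\bar Q\zeta_S)\,r\big)$;
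\item[(b)] those of $-2i\mu Q$;
\item[(c)] those with no factor in $S$, or with $|\ell|>L$;
\item[(d)] the slow ones with $k''\in S$ of type (R1), (R2) or (R3);
\item[(e)] the rest.
\end{itemize}
A trivial monomial with a factor in $S$ belongs to (b). By Lemma \ref{slow}(ii) and
(iii), a slow nontrivial monomial with $k''\notin S$ belongs to (a) or (c). So a monomial
of class (e) is of one of two kinds. Either its divisor is at least $N/2$, or its divisor
is at least $\rho^4$ and its three modes have first coordinates larger than $R$ in modulus.

Dividing these monomials by $\pm i$ times their divisors gives a quadratic map
$B(\theta,\zeta)$ such that
\[
\om\cdot\partial_\theta B+d_\zeta B\,(\D-2iM)\zeta-(\D-2iM)B=\mathcal Q_{\rm(e)} .
\]
For a fixed harmonic, fixed signs and a fixed factor in $S$, $B$ is a shift composed with
a bounded multiplier. So its bilinear norm is $O(\rho^{-4})$. Replacing $-2iM$ by $\Zc$
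in this identity produces a quadratic error of norm $O(\vt)$. Indeed, the error is
$O(N^{-1})$ for the first kind of monomials and $O(\rho^{-4}L/R)$ for the second.

$\bullet$ \emph{Decomposition of the solution.} We look for
\[
u=v+\Xi(\theta)\big(\zeta+B(\theta,\zeta)\big),
\]
where $v\in H^{\bar s}(\T)$ and
\[
\dot v=\D v-i|v|^2v-2i\mu v+\Xi f,\qquad\dot\theta_n=\om_n(I(v))+2\mu,\qquad
\dot\zeta=(\D+\Zc)\zeta+Y .
\]
Here $f$ has spectrum in $\B$, and $Y$ has spectrum outside $\B$. Substitution shows that
$u$ solves \eqref{nls} if
\begin{equation}\label{fY}
f+Y+d_\zeta B\,Y=\mathcal Q_{\rm(a)}+\mathcal Q_{\rm(d)}+\Rc_1+\Rc_2,\qquad
\Rc_2=(\Vc_v-\Vc_Q)\zeta_S .
\end{equation}
Class (b) has been cancelled by the term $-2i\mu v$. The remainder $\Rc_1$ is a smooth
function of $(v,\theta,\zeta)$. It collects:
\begin{itemize}
\item[--] the term in $\mathcal P$, class (c), and the quadratic error above;
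\item[--] the errors made by replacing $\Xi^{\pm1}$ with $1$ in the nonlinear terms;
\item[--] the terms of degree at least three in $(\zeta,v-Q)$, and $\eta(\Vc_v-\Vc_Q)r$;
\item[--] the terms in $(\dot\theta-\om)\cdot\partial_\theta\Xi$ and
$(\dot\theta-\om)\cdot\partial_\theta B$.
\end{itemize}
Since $\|d_\zeta B\|\lesssim\rho^{-4}\eta\lesssim\vt$, equation \eqref{fY} determines $f$
and $Y$. We thus have a semilinear system for $(v,\theta,\zeta)$, which is locally well
posed.

At $t=0$ we take $\theta=\theta^0$ and $v=Q+\Xi f_0$, with $f_0$ supported in $\B$. The
equation $f_0+\zeta+B=\Xi^{-1}(u(0)-Q)$ is solved by contraction, and gives
$\|f_0\|+\|\zeta(0)-\zeta^0\|\lesssim\vt\eta$.

$\bullet$ \emph{Bootstrap.} Put
$E=\|v-Q(\theta)\|_{L^2}+R^{-\bar s}\|v-Q(\theta)\|_{H^{\bar s}}$, and assume
\begin{equation}\label{boot}
E\le\rho^{-3}\vt\eta,\qquad\|r\|\le\rho^{-6}\vt .
\end{equation}
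By \eqref{lip}, \eqref{norms} and the choice of $\gamma$, we have
\begin{gather*}
\|v-Q\|_{H^{\bar s}}=o(1),\qquad|\dot\theta-\om|\lesssim E+\eta^2,\\
\|v-Q\|_*\le\rho^3\eta,\qquad\|r\|_*\le\rho^3,\qquad\|r\|_*\|r\|\le\vt .
\end{gather*}
Going through the list above, we obtain $\|\Rc_1\|+\|d_\zeta B\,Y\|\lesssim\vt\eta^2$ and
$\|\Rc_2\|\lesssim\eta E$.

Only the frequencies of $|v|^2-|Q|^2$ and $v^2-Q^2$ larger than $N/2$ contribute to
$\Pi_\B\Rc_2$. These two functions are $O(RE)$ in $H^1$. Hence
$\|\Pi_\B\Rc_2\|\lesssim\eta ER/N\le\vt\eta^2$. Classes (a) and (d) have no output in $\B$,
so $\|f\|\lesssim\vt\eta^2$.

Up to the forcing $d\Psi^{-1}(v)\Xi f$, the sequences $\Psi^{-1}(v)$ and
$\Psi^{-1}(Q(\theta))$ rotate with the same frequencies. Near $\Tc(I^\infty)$, the
derivatives of $\Psi^{\pm1}$ are bounded in $L^2$ and in $H^{\bar s}$. Therefore
\[
E\lesssim\vt\eta+\vt\eta^2L/\kappa\lesssim\rho^{-2}L\,\vt\eta .
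\]

We turn to $r$. Class (a) is skew-adjoint on $L^2$. Its commutator with the weight is
$O(\rho^3\eta)=O(\rho\kappa)$, because $W$ is $O(\rho^3/N)$-Lipschitz. By Lemma
\ref{slow}(iii), the monomials of class (d) with output in $\mathcal O$ are linear in
$\bar r$. Their total coefficient is $O(\kappa|b^\perp|)$ for (R2), and $O(\rho^3\eta)$ for
(R3) by \eqref{Qbound}. Thus
\[
\Big|\frac d{dt}\|r\|\Big|\lesssim\kappa(\rho+|b^\perp|)\|r\|+\rho^{-3}\vt\eta .
\]
With \eqref{aslong}, this gives $\|r\|\lesssim\rho^{-5}L\,\vt$. Both bounds in \eqref{boot}
are improved, so they persist. Together with \eqref{norms}, they imply \eqref{e1}.

$\bullet$ \emph{Transverse estimates.} The functions $v$ and $Q$ do not depend on $y$. So
each term of $\Rc_1^\perp$, $\Rc_2^\perp$ and $(d_\zeta B\,Y)^\perp$ contains a factor
$\zeta^\perp$. Estimating the other factors in $\|\cdot\|_*$ bounds these terms by
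$O(\rho^3\eta\|\zeta^\perp\|)$, for $\|\cdot\|$ and for the $L^2$ norm. The same bound holds
for the terms of (a) and (d) which pair $\zeta_S^\perp$ with $r-r^\perp$. The argument just
used for $r$ now gives the first part of \eqref{e3}. The second part follows from the
bounds on $\Xi-1$ and $B$.

$\bullet$ \emph{Internal modes.} Take $\phi_k=\varphi_k+\int_0^t(\lambda_k+Z_k(\theta))\,dt'$.
The harmonics $\ell\neq0$ of $Z_k$ satisfy $\sum\ell_n=0$, so $\ell\cdot\om=\ell\cdot\tom$.
By Lemma \ref{tune2}(c), \eqref{tuned} and $H$-freeness, $|\ell\cdot\om|\ge\rho^4$ unless
$\ell=\sum j_i\ell^i$ with $|j|>H$. The latter harmonics have total size
$O(\rho^H)=O(\rho^3\kappa)$. Integrating the others by parts, we get
$\phi_k=\varphi_k+\Omega_kt+O(\rho)$.

The monomials (R1) of the $i$-th triad are
$-2i\overline{Q_{\ell^i}}e^{i\ell^i\cdot\theta}\zeta_k\zeta_l$ in $\dot\zeta_{k+l}$, and
$-2iQ_{\ell^i}e^{-i\ell^i\cdot\theta}\zeta_{k+l}\bar\zeta_l$ in $\dot\zeta_k$, and similarly
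in $\dot\zeta_l$. By Lemma \ref{tune2}(b) and the choice of adapted phases, they give
\eqref{model} with coefficients $g_i^N+O(\rho)$. The monomials (R3) and the remainders
have been estimated above. This proves \eqref{e2}.
\end{proof}

\section{The reduced model}\label{S3}

The system \eqref{model} depends only on $m$ and on the couplings $g_i$. Let $\mathbf 1$
be the equilibrium which equals $1$ on $S_0$ and $0$ elsewhere. Recall that $\tau$ runs
backwards. So we look for an orbit which leaves $\mathbf 1$ and moves the mass of $c^0$
down to $c^{m+1}$.

\begin{lemm}\label{orbit}
For all $m\geq0$ and $\epsilon>0$, there are couplings $g_i\ge1$ and a real solution
$b^\star$ of \eqref{model} such that $b^\star(\tau)-\mathbf 1=O(e^\tau)$ as
$\tau\to-\infty$, and
\[
\sum_j(b^\star_{c^j})^2\equiv1,\qquad|b^\star_k|^2\le2\ \text{ for all }k,\qquad
b^\star_{c^{m+1}}(0)^2\ge1-\epsilon^2 .
\]
\end{lemm}

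\begin{proof}
Real solutions conserve the quantities
\[
\sum_jb_{c^j}^2,\qquad b_{a^j}^2+b_{l^j}^2,\qquad b_{h^j}^2-b_{l^j}^2-\sum_{j'>j}b_{c^{j'}}^2,
\]
with no term $b_{l^j}$ when $j=0$. So the first two displayed claims follow from the
convergence to $\mathbf 1$.

We argue by induction on $m$. For $m=0$, take the coupling $1$, with $b_{c^0}=-\tanh\tau$
and $b_{c^1}=b_{h^0}=1/\cosh\tau$.

Suppose we have a solution for the length $m-1$, which we call the old one. Give the two
new triads a large common coupling $g$. Write $a,h,l,c,\tilde c$ for the components on
$a^m,h^m,l^m,c^m,c^{m+1}$. Then
\[
a'=-ghl,\quad l'=gha,\quad h'=g(al+c\tilde c),\quad\tilde c'=ghc,\quad c'=F-gh\tilde c,
\]
where $F$ is the corresponding component of the old vector field.

Start at time $-\tau_1$ from the old solution, with $a=\cos\psi_0$, $l=h=\sin\psi_0$ and
$\tilde c=0$. Then $a=\cos\psi$, $l=\sin\psi$ and $h^2=\sin^2\psi+\tilde c^2$, where
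$\psi'=gh$. Since $|c|\le1$, we have $|\tilde c|\le\psi$. Until $\psi$ reaches $\pi/2$, it
follows that
\[
g\sin\psi\le\psi'\le\sqrt2\,g\psi .
\]
By continuity, we can choose $\psi_0\in(0,\pi/2)$ so that this happens at $\tau=0$. Then
$\tan(\psi/2)\le e^{g\tau}$ on $[-\tau_1,0]$.

The old system is now forced by $gh\tilde c=O(ge^{2g\tau})$. If $g$ exceeds its Lipschitz
constant, Gronwall's lemma shows that the old variables stay within $O(e^{2g\tau})$ of the
old solution. The constant does not depend on $g$ or $\tau_1$. Therefore
\[
\big(e^{-i\psi}(c+i\tilde c)\big)'=e^{-i\psi}F=c_{\rm old}'+O(e^{g\tau}).
\]
Integration gives $\tilde c(0)=c_{\rm old}(0)+O(g^{-1}+e^{-g\tau_1})$. We take $g$ large
and let $\tau_1\to\infty$ along a subsequence.
\end{proof}

Next we place the modes so that this motion changes the $H^s$ norm by a large factor.
The condition $s>1$ is essential here.

\begin{lemm}\label{geom}
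For every $\epsilon>0$ there is $m$ such that, for every $H$, some $H$-free network of
length $m$ satisfies
\begin{equation}\label{small}
\sum_{\ks\in\Ss\setminus\{c^0,\dots,c^m\}}|\ks|^{2s}<\epsilon^2|c^0|^{2s}.
\end{equation}
\end{lemm}

\begin{proof}
Identify $\R^2$ with $\C$. For real parameters $t_0,\dots,t_m$, put
\[
c^0=1+t_0^2,\quad c^{j+1}=\frac{c^j}{1+it_j},\quad h^j=it_jc^{j+1},\quad
a^j=\frac{|h^j|^2}{\operatorname{Re}h^j},\quad l^j=a^j-h^j .
\]
The triad relations hold, with orthogonal summands.

$\bullet$ \emph{Size.} Take $t_0>0$ small. For $j\ge1$ take $t_j=(-1)^jt$ with $0<t\ll t_0$,
and let $m=\lceil t^{-1-s}\rceil$. The argument of $c^j$, $j\geq1$, stays within $t$ of
$-\arctan t_0$. So $|h^j|,|a^j|,|l^j|\le Ct/t_0$ for $j\ge1$. The sum in \eqref{small} is
at most
\[
C\big(t_0^{2s}+m(t/t_0)^{2s}+(1+t^2)^{-ms}\big).
\]
The last two terms vanish as $t\to0$. Hence \eqref{small} holds on a nonempty open box of
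parameters.

$\bullet$ \emph{Congruences.} We choose rational $t_j$ in this box, with $t_0\equiv2$ and
$t_j\equiv1$ modulo $5$ for $j\geq1$. The line $\ks_1=2\ks_2$ of $(\Z/5\Z)^2$ is stable
under multiplication by $i$, and $1+i$ is invertible modulo $5$. So $c^1=1-it_0$, the later
$c^j$ and all the $h^j$ reduce to nonzero points of this line. Also $c^0\equiv a^j\equiv0$
and $l^j\equiv-h^j$. Clearing denominators by an integer prime to $5$, we get
$\Ss\subset\Lambda_1$ and (N1).

$\bullet$ \emph{Genericity.} The other conditions hold for the first triad. We choose
$t=t_j$ inductively. The new vectors $\tilde c=c^{j+1}$, $h$, $a$, $l$ are distinct
nonconstant rational functions of $t$. The old vector $c=c^j$ has $c_1c_2\ne0$, and
\[
a=\frac{|c|^2t}{tc_1-c_2},\qquad y:=\operatorname{Im}h=\frac{t(c_1+tc_2)}{1+t^2}.
\]
For (N2), it suffices to check that no unwanted relation holds identically in $t$. Let
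$\ks$ be an old vector and $x$ a new one.
\begin{itemize}
\item[--] $x\cdot\ks\not\equiv0$. Indeed the directions of $\tilde c,h,l$ vary, and
$\ks_1\ne0$.
\item[--] $(x-\ks)\cdot\ks\not\equiv0$. Indeed $x\to0$ as $t\to0$ or as $t\to\infty$.
\item[--] $(\ks-x)\cdot x\equiv0$ means that $x$ stays on the circle of diameter $[0,\ks]$.
This is impossible for $a$ and $l$, which are unbounded. For $\tilde c$ and $h$ it forces
$\ks=c$, which gives a triad.
\end{itemize}
The only pairs of new vectors which do not lie in a common triad are $(\tilde c,a)$ and
$(\tilde c,l)$. For $x\in\{a,l\}$ and $t\to0$, both $|x|$ and $|x\cdot\tilde c|$ are
comparable to $|t|$. This excludes the three relations.

The two new values of $d_i$ are $y(c_2-y)$ and $-y^2$. No nontrivial combination of them is
constant. So $H$-freeness also excludes only finitely many $t$.

For (N3), it suffices that the following functions take values which are not squares:
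\[
-y(c_2-y),\qquad A^2-4y^2\ \text{ for each old }(A,0)\in\Ss_0,\qquad
a^2+4d_i\ \text{ for each old triad.}
\]
Each has a simple zero on the Riemann sphere, so none is a square in $\C(t)$. For the first,
the zero is $t=0$. For the second, $y$ has degree two, and its critical values
$(c_2\pm|c|)/2$ are not opposite. For the third, $a$ has degree one and $d_i\neq0$. By
Hilbert's irreducibility theorem with approximation \cite[Chapter 3]{Se}, the rationals at
which finitely many such functions take no square value are dense in $\R\times\Q_5$. So a
suitable $t_j$ exists.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{S4}

Let $\Tc=\Tc(I^0)$ and $\epsilon=\delta/(8K)$. We make the following choices, in this order:
$m$ from Lemma \ref{geom}; $g_i$ and $b^\star$ from Lemma \ref{orbit}; $H\geq s/\gamma+5$
from Lemma \ref{tune1}; an $H$-free network satisfying \eqref{small}; and its dilate from
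Lemma \ref{tune1}. We set $\eta_0=2K|c^0|^{-s}$.

Let $\Tc'$ be the finite-gap torus with the actions of Lemma \ref{tune2} on $\A\cup\A'$, and
the action $\eta^2$ on each mode of $S_0$. Its points satisfy
\begin{equation}\label{final}
\Big\|q'-Q(\theta)-\sum_{k\in S_0}z_{k_1}e^{ik_1x}\Big\|\lesssim\eta/N,\qquad
\|q'\|_{H^j}\le C_jN^j .
\end{equation}
To see this, apply \eqref{cauchy} with the modes of $S_0$ added to $\A'$. This gives the
second bound, and shows that the terms of degree at least two in these modes are
$O(\eta^2)$. The remaining terms of degree one are $O(N\eta)$ in $H^2$ by (B1). Up to an
exponentially small error, their frequencies are comparable to $N$.

By \eqref{final}, Proposition \ref{NF} applies near each point of $\Tc'$. We choose the
adapted phases so that $b(0)=\mathbf 1+O(\vt)$.

We first describe the linearised flow along $\Tc'$. Write $U_{q'}(t)$ for the differential
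of the time-$t$ flow at $q'$.

\begin{defi}\label{split}
A finite-gap torus is \emph{split in $H^s_P$, with step $T$,} if there are an integer
$n\geq1$, an equivalent norm on $H^s_P$, and at each point $q'$ a decomposition
$1=P^++P^-+P^0$ into operators of norm at most $2$, such that
\[
100\,\|U_{q'}(T)P^+\|,\qquad100^{-1}\|U_{q'}(-T)P^-\|,\qquad100^{-n}\|U_{q'}(-nT)P^0\|
\]
are at most $1/10$. All these bounds are required for this norm and for the $L^2$ norm.
\end{defi}

The linearisation of \eqref{model} at $\mathbf 1$ is symmetric for the real scalar product.
Let $E^+$ be the space where $b_k=\bar b_l$ for the summands of each triad with top in $S_0$,
and where all other components vanish. The eigenvalues on $E^+$ are couplings $g_i\ge1$.
Those on its orthogonal complement are at most $0$.

\begin{prop}\label{issplit}
For $N$ large, $\Tc'$ is split in $H^s_P$, with $T=\kappa^{-1}\log10^4$, the norm
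$\|\cdot\|$, and $n=O(\log N)$.
\end{prop}

\begin{proof}
Let $P^0$ be the average in $y$. It commutes with $U_{q'}$. The torus $\Tc'$ converges in
$H^1$ to $\Tc(I^\infty)$, so (B3) gives $\|U_{q'}(t)P^0\|_{H^1\to H^1}\lesssim1+|t|$. Since
$U_{q'}$ is symplectic, the same bound holds in $H^{-1}$.

If $w$ solves the linearised equation, then $\dot w$ solves it with the source
$\dot\Vc_{q'}w$. By \eqref{final}, we also have
$\|w\|_{H^{j+2}}\lesssim\|\dot w\|_{H^j}+N^C\|w\|_{H^j}$. Induction on $j$ and interpolation
give, for both norms,
\begin{equation}\label{poly}
\|U_{q'}(t)P^0\|\le N^C(1+|t|)^C .
\end{equation}
So the third bound holds with $n=O(\log N)$.

Let $P^+$ be the orthogonal projection onto $E^+$ in the coordinates $e^{i\varphi_k}w_k$, and
let $P^-=1-P^0-P^+$. Apply Proposition \ref{NF} to $q'+\varsigma w$ with $P^0w=0$, divide by
$\varsigma$, and let $\varsigma\to0$. On bounded intervals of $\tau$, the internal components
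follow the linearisation of \eqref{model} at $\mathbf 1$, and the norm of the external
components is constant. Both statements hold up to $o(1)\|w\|$. Hence
$\|U_{q'}(T)P^+\|\le10^{-4}+o(1)$ and $\|U_{q'}(-T)P^-\|\le1+o(1)$.
\end{proof}

Let $\mathcal X$ be the space of sequences $(h_j)$, in a given Banach space, such that
$100^j\|h_j\|\to0$. Its norm is $\sup100^j\|h_j\|$.

\begin{lemm}\label{green}
Let $(A_j)_{j\ge0}$ be operators which are uniformly bounded, together with their inverses,
and let $U(i,j)$ be their propagator. Suppose that $1=P_j^++P_j^-+P_j^0$, with norms at most
$2$. Suppose that
\[
100\|U(j+1,j)P^+_j\|,\qquad100^{-1}\|U(j-1,j)P^-_j\|,\qquad100^{-n}\|U(j-n,j)P^0_j\|
\]
are at most $1/4$ whenever they are defined. Then the operator
$(\mathcal Lh)_j=h_j-A_{j-1}h_{j-1}$, $j\ge1$, has a right inverse $G$ on $\mathcal X$, of norm
at most four times that of the operator $G_0$ defined below.
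\end{lemm}

\begin{proof}
With $f_0=0$, put
\[
(G_0f)_j=P_j^+f_j-U(j,j+1)P^-_{j+1}f_{j+1}-\sum_{i=1}^nU(j,j+i)P^0_{j+i}f_{j+i}.
\]
Then
\[
(f-\mathcal LG_0f)_j=U(j,j-1)P^+_{j-1}f_{j-1}+U(j,j+1)P^-_{j+1}f_{j+1}+U(j,j+n)P^0_{j+n}f_{j+n}.
\]
So $\|1-\mathcal LG_0\|\le3/4$, and we take $G=G_0(\mathcal LG_0)^{-1}$.
\end{proof}

Fix a solution $q'$ on $\Tc'$.

\begin{lemm}\label{stable}
Let $A$ be a large constant. For each $w$ in the range of $P^+$ at $q'(0)$ with
$\|w\|=N^{-A}$, there is a solution $u_w$ in $H^s_P$, continuous in $w$, such that
\begin{gather}
\|u_w(0)-q'(0)-w\|\le\tfrac13\|w\|,\qquad\sup_{t\ge0}\|u_w(t)-q'(t)\|_{H^s}=o(1),\notag\\
100^{t/T}\|u_w(t)-q'(t)\|_{H^s}\to0\quad\text{as }t\to+\infty.\label{rate}
\end{gather}
\end{lemm}

\begin{proof}
Apply Lemma \ref{green} to $A_j=U_{q'(jT)}(T)$. By \eqref{poly}, $\|G\|\le N^C$. The sequences
annihilated by $P^0$ form an invariant subspace. On it, $\|1-\mathcal LG_0\|\le1/5$ and
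$\|G_0\|\le2.1$, so $\|G\|\le3$.

Let $h^*=(w,0,0,\dots)$. Then $\|\mathcal Lh^*\|\le\|w\|/10$. So
$h^{\rm lin}=h^*-G\mathcal Lh^*$ solves $\mathcal Lh=0$, and
$\|h^{\rm lin}_0-w\|\le0.3\|w\|$.

The linearised flow is $O(N^C)$ for $|t|\le T$. By Duhamel's formula, the nonlinear part
$\mathcal M_j$ of the time-$T$ map at $q'(jT)$ satisfies $\|d\mathcal M_j(h)\|\le N^C\|h\|$ for
$\|h\|\le N^{-C}$. For $A$ large, we can therefore solve
$h=h^{\rm lin}+G\big((\mathcal M_{j-1}(h_{j-1}))_j\big)$ by contraction, with
$h-h^{\rm lin}=O(N^{C-2A})$. We take $u_w(0)=q'(0)+h_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
We follow $u_w$ towards the past, that is for $\tau>0$, using Proposition \ref{NF}. Let $x$ be
the projection of $b$ onto $E^+$, and let $y=(|b^\perp-x|^2+\|r^\perp\|^2)^{1/2}$.

Near $\mathbf 1$, the strong unstable manifold of \eqref{model} is a graph over $E^+$, and
$b^\star$ lies on it. Choose $\tau_0$ very negative. Let $x^\star\ne0$ be the projection of
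$b^\star(\tau_0)$, and put $r_0=|x^\star|$. This is a small constant.

$\bullet$ \emph{Leaving the torus.} Initially $y<|x|$. As long as $y\le|x|\le r_0$ and
$|b_k-1|\le r_0$ on $S_0$, estimates \eqref{e2} and \eqref{e3} give
\[
\tfrac12|x|\le|x|'\le C|x|,\qquad y'\le(Cr_0+o(1))|x|,\qquad
|b_k'|\lesssim|x|^2+\rho\quad(k\in S_0).
\]
So these conditions and \eqref{aslong} persist until $|x|$ reaches $r_0$. This happens at a
time $\tau(w)$ which is comparable to $\log N$ and continuous in $w$. Up to that time,
$|b_k-1|\lesssim|x|^2+\rho\log N$ on $S_0$.

The map $w\mapsto x(\tau(w))/r_0$ sends a sphere of $E^+$ to the unit sphere. Since $x$ never
vanishes, it is homotopic to $w\mapsto x(0)/|x(0)|$. By Lemma \ref{stable}, it is therefore
homotopic to the radial projection, so it is onto. Choose $w$ with $x(\tau(w))=x^\star$.

$\bullet$ \emph{Following the reduced orbit.} Any limit of $b(\tau(w)+\cdot)$ as $N\to\infty$
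solves \eqref{model}, and stays within $O(r_0e^{\tau/2})$ of $\mathbf 1$ for $\tau\le0$. So it
lies on the strong unstable manifold, above $x^\star$ at time $0$. It is therefore
$b^\star(\tau_0+\cdot)$. If $C_0$ is large, the convergence holds up to time $|\tau_0|+1$.

Now use Lemma \ref{orbit}, \eqref{small} and the inequality $|c^j|\le|c^0|$. On the whole
interval, $\|\zeta_S\|_{H^s}\le2K\sqrt{1+2\epsilon^2}+o(1)$. At the time
$t_*=-(\tau(w)+|\tau_0|)/\kappa$, we have
\[
\|\zeta_S\|_{H^s}\le2\sqrt3\,K\epsilon+o(1)\le\delta/2 .
\]
This remains true for $|t-t_*|\le\rho^{-5}$, because $\kappa\rho^{-5}\to0$.

$\bullet$ \emph{Matching the angles.} By Lemma \ref{tune2}(c), for each fixed
$\ell\in\Z^\A\setminus\{0\}$ the mean of $e^{i\ell\cdot\tom t}$ over this interval tends to
zero. By Weyl's criterion and \eqref{e1}, at some time $t_1$ in the interval,
$(\theta_n(t_1)-2Mt_1)_{n\in\A}$ is within $o(1)$ of the angles of $q(0)$.

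Set $u(t)=e^{2iMt_1}u_w(t+t_1)$, and transform $q'$ in the same way. By \eqref{e1} and Lemma
\ref{tune1}(d), $\|u(0)-q(0)\|_{H^s}\le\delta$ for $N$ large. By \eqref{final}, the mode $c^0$
alone contributes $2K+o(1)$ to the $H^s$ norm of each point of $\Tc'$. The distance bounds
follow from \eqref{e1}, \eqref{final} and Lemma \ref{stable}.
\end{proof}

We have also shown that $\Tc'$ is split in $H^s_P$, and that $u-q'$ decays as in \eqref{rate}.

\section{Proof of Theorem \ref{thm2}}\label{S5}

We must show that a new transfer does not destroy the earlier ones. Put $\sigma=(1+s)/2$. Given
a finite-gap torus $\Tc$ and solutions $v_\nu$, $v$, we write $v_\nu\Rightarrow_\Tc v$ if:
\begin{itemize}
\item $v_\nu(0)\to v(0)$ in $H^s$;
\item $\sup_{\nu,\,t\ge0}\|v_\nu(t)\|_{H^s}<\infty$;
\item $\dist_{L^2}(v_\nu(t),\Tc)\to0$ as $\min(\nu,t)\to\infty$.
\end{itemize}
By interpolation, the last convergence also holds in $H^\sigma$.

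\begin{lemm}\label{glue}
Let $\Tc'$ be split in $H^s_P$, with step $T$. It has an open neighbourhood $\Nc$ in $H^\sigma$
with the following property. Let $\Tc\subset\Nc$ be a finite-gap torus, and let $u,v,v_\nu$ be
solutions in $H^s_P$ such that
\[
100^{t/T}\|u(t)-v(t)\|_{H^s}\to0\quad\text{as }t\to+\infty,\qquad v_\nu\Rightarrow_\Tc v .
\]
Then, for $\nu$ large, there are solutions $u_\nu$ in $H^s_P$ such that
\[
100^{t/T}\|u_\nu(t)-v_\nu(t)\|_{H^s}\to0\quad\text{as }t\to+\infty,\qquad u_\nu\Rightarrow_\Tc u .
\]
\end{lemm}

\begin{proof}
For $0<\epsilon<1$, put $\|h\|_\epsilon=\|h\|_{L^2}+\epsilon\|h\|$, where $\|\cdot\|$ is the
norm of Definition \ref{split}. The bounds of that definition hold for $\|\cdot\|_\epsilon$.
The operators $U_{q'}(t)$, for $|t|\le nT$, are bounded for this norm uniformly in $\epsilon$.

Let $\delta_0>0$. Choose $\Nc$ so small that a solution which passes through $\Nc$ stays
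$\delta_0$-close in $H^\sigma$ to a solution $q'$ on $\Tc'$, for a time $nT$ in both directions.
This applies to $v_\nu$ near the time $jT$, when $j\ge j_0$ and $\nu$ is large. The tame product
estimate gives
\[
\|(\Vc_{v_\nu}-\Vc_{q'})h\|_\epsilon\le C\delta_0\|h\|_\epsilon+C_1\epsilon\|h\|_{H^\sigma}
\le\big(C\delta_0+CC_1\epsilon^{1-\sigma/s}\big)\|h\|_\epsilon .
\]
Here $C$ depends only on $\Tc'$, while $C_1$ also depends on the $H^s$ bound for the $v_\nu$. We
fix $\delta_0$ in terms of $\Tc'$ alone, and then we fix $\epsilon$. By Duhamel's formula, Lemma
\ref{green} applies to the linearisation along $(v_\nu(jT))_{j\ge j_0}$. Its right inverse is
bounded uniformly in $\nu$ and $j_0$.

Let $\mathcal F$ be the time-$T$ map, and let $w_j=(u-v)(jT)$. We look for $h\in\mathcal X$ with
\[
w_{j+1}+h_{j+1}=\mathcal F(v_\nu(jT)+w_j+h_j)-\mathcal F(v_\nu(jT)),\qquad j\ge j_0 .
\]
At $h=0$, the error is $O(\|w_j\|+\|w_{j+1}\|)$, and for each $j$ it tends to zero as
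$\nu\to\infty$. Since $w\in\mathcal X$, the error tends to zero in $\mathcal X$. The derivative
of the equation with respect to $h$ differs from $\mathcal L$ by
$O(\sup_{j\ge j_0}(\|w_j\|+\|h_j\|))$. We enlarge $j_0$ to make this small. The contraction
principle then gives solutions $h^\nu\to0$ in $\mathcal X$.

Let $u_\nu$ be the solution with $u_\nu(jT)=v_\nu(jT)+w_j+h^\nu_j$ for $j\geq j_0$. Continuity of
the flow on $[0,j_0T]$ gives $u_\nu(0)\to u(0)$. Moreover $u_\nu-v_\nu$ is bounded in $H^s$ and
decays as $t\to+\infty$, uniformly in $\nu$. So $u_\nu\Rightarrow_\Tc u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We construct by induction integers $P_1\mid P_2\mid\cdots$ prime to $5$, tori $\Tc_j$ which are
split in $H^s_{P_j}$ with step $T_j$, neighbourhoods $\Nc_j$ as in Lemma \ref{glue}, and times
$t_j$. We require that
\begin{equation}\label{large}
\|f\|_{H^s}\ge j\qquad\text{for every $f$ in the $H^\sigma$ closure of }\Nc_j .
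\end{equation}
At stage $J$ we also have solutions $u^0_J,\dots,u^J_J$, the last of which lies on $\Tc_J$. For
$1\le j\le J$, they satisfy:
\begin{itemize}
\item[(1)] $u_J^{j-1}$ and $u^j_J$ take values in $H^s_{P_j}$, and
$100^{t/T_j}\|u^{j-1}_J(t)-u^j_J(t)\|_{H^s}\to0$;
\item[(2)] $\Tc_J\subset\Nc_j$, and $u^0_J(t)\in\Nc_j$ for all $t\ge t_j$.
\end{itemize}
We start from $\Tc_0=\{0\}$, $P_0=1$ and $u^0_0=0$.

Suppose stage $J$ is built. Apply Theorem \ref{thm1} to $q=u^J_J$, with the integer $P_J$, with
$K=J+1$ and with $\delta=1/\nu$. We get solutions $v^J_\nu\Rightarrow_{\Tc_J}u_J^J$. Each one
converges, as in \eqref{rate}, to a solution $q'_\nu$ on a split torus $\Tc'_\nu$.

Now apply Lemma \ref{glue} with the split tori $\Tc_J,\Tc_{J-1},\dots,\Tc_1$ in turn, each time
with $\Tc=\Tc_J$. This gives solutions $v^j_\nu\Rightarrow_{\Tc_J}u^j_J$ for $0\le j<J$, and the
family $(v^j_\nu)_j$ satisfies (1).

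For $\nu$ large, (2) also holds with $\Tc'_\nu$ and $v^0_\nu$. Indeed, $\Tc'_\nu$ approaches the
compact set $\Tc_J\subset\Nc_j$ in $H^\sigma$. Suppose next that $v^0_\nu(t_\nu')\notin\Nc_j$
along a subsequence, with $t'_\nu\ge t_j$. If $(t'_\nu)$ has a finite limit point, continuity of
the flow contradicts (2) for $u^0_J$. If $t'_\nu\to\infty$, then $v^0_\nu(t'_\nu)$ approaches
$\Tc_J$, which is again a contradiction.

Fix such a $\nu$ with $\|v^0_\nu(0)-u^0_J(0)\|_{H^s}\le2^{-J-1}\eps$. Put
\[
u^j_{J+1}=v^j_\nu\quad(0\le j\le J),\qquad u^{J+1}_{J+1}=q'_\nu,\qquad\Tc_{J+1}=\Tc'_\nu,
\]
and let $P_{J+1}$ be the integer given by Theorem \ref{thm1}. The torus $\Tc_{J+1}$ is compact in
$H^s$, so some truncation of the $H^s$ norm to finitely many modes exceeds $J+1$ on it. Hence
\eqref{large} holds for a small enough $\Nc_{J+1}$. By (1), $u^0_{J+1}(t)$ approaches $\Tc_{J+1}$
as $t\to+\infty$, and this provides $t_{J+1}$. The induction is complete.

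The data $u^0_J(0)$ converge in $H^s$ to a function of norm at most $\eps$. Let $u$ be the
solution with this datum. For each fixed $t$, $u^0_J(t)\to u(t)$ in $H^s$. By (2) and
\eqref{large},
\[
\|u(t)\|_{H^s}\ge j\qquad\text{for all }t\ge t_j\text{ and all }j\ge1 .\qedhere
\]
\end{proof}

\end{document}
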